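\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cU{\mathcal{U}}
\def\cW{\mathcal{W}}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\aa{\mathfrak{a}}
\def\bk{\mathbf{k}}
\def\one{\mathbf{1}}
\def\la{\langle}
\def\ra{\rangle}
\def\eW{e_{\mathrm{Wu}}}
\def\lat{\mathrm{lat}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Wu's Formula for the Ground State Energy of the Dilute Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the third order expansion of Wu, Hugenholtz-Pines and Sawada for the ground state energy density of the dilute Bose gas in the thermodynamic limit. The upper and lower bounds match up to a relative error of order $\rho\aa^3$. They hold for every repulsive radial interaction of finite range, including hard spheres.
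\end{abstract}

\section{Introduction}

Let $N$ bosons move in a cube with Dirichlet boundary conditions, with Hamilton operator
\begin{equation}\label{eq:H}
H=\sum_{i=1}^N-\Delta_i+\sum_{1\le i<j\le N}V(x_i-x_j).
\end{equation}
The potential $V:\bR^3\to[0,\infty]$ is measurable and radial, and it vanishes for $|x|>R$. It may have a hard core, so (\ref{eq:H}) is understood as a quadratic form. The scattering length $\aa\le R$ is defined by
\[
8\pi\aa=\inf\Big\{\int\big(2|\nabla f|^2+V|f|^2\big)\,dx\ :\ 1-f\in\dot H^1(\bR^3)\Big\}.
\]
We write $e(\rho)$ for the thermodynamic limit, at density $\rho$, of the ground state energy per unit volume, and we set
\begin{equation}\label{eq:Wu}
\eW(\rho)=4\pi\aa\rho^2\Big(1+\frac{128}{15\sqrt\pi}\sqrt{\rho\aa^3}+8\Big(\frac{4\pi}3-\sqrt3\Big)\rho\aa^3\log(\rho\aa^3)\Big).
\end{equation}

\begin{theorem}\label{thm:main}
Let $V:\bR^3\to[0,\infty]$ be measurable, radial and supported in $\{|x|\le R\}$, with scattering length $\aa>0$. There are $c,C>0$, depending only on an upper bound for $R/\aa$, such that
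\[
|e(\rho)-\eW(\rho)|\le C\aa^4\rho^3\qquad\text{for all }0<\rho\aa^3\le c .
\]
\end{theorem}

The square root term in (\ref{eq:Wu}) goes back to Lee-Huang-Yang \cite{LHY}. The logarithmic term was found by Wu \cite{Wu}, for hard spheres, and by Hugenholtz-Pines \cite{HP} and Sawada \cite{Sa}. The next term has the size of our error and is expected to depend on more than $\aa$. The leading order was proved by Dyson \cite{Dy} and Lieb-Yngvason \cite{LY}. At second order, the lower bound is due to Fournais-Solovej \cite{FS1,FS2} and the upper bound, for sufficiently regular $V$, to Yau-Yin \cite{YY}; see also \cite{BCS}. Basti, Brooks, Cenatiempo, Olgiati and Schlein recently extended the second order upper bound to hard spheres \cite{BBCOS1} and to all even repulsive potentials of finite range \cite{BBCOS2}, with relative error $(\rho\aa^3)^{1/2+\delta}$ for a small $\delta>0$. The third order was resolved in the Gross-Pitaevskii regime in \cite{COSS}. In the thermodynamic limit, the closest result is that of Brooks, Oldenburg, Saint Aubin and Schlein \cite[Theorem 1]{BOSS}. For radial, compactly supported $0\le V\in L^2(\bR^3)$, it states that
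\begin{equation}\label{eq:BOSS}
e(\rho)\le\eW(\rho)+C_V\,\aa^4\rho^3
\end{equation}
if $\rho\aa^3$ is small. The matching lower bound is listed as open in \cite{BOSS,BBCOS2}.

Theorem \ref{thm:main} supplies this lower bound, and it extends (\ref{eq:BOSS}) to singular potentials. We use (\ref{eq:BOSS}), for a single bounded potential, in the proof of the upper bound. The lower bound is independent of earlier results on the energy expansion. The upper bound in \cite{BOSS} also allows certain potentials with a negative part; these are not covered here.

We first prove (\ref{eq:Wu}) for a Bose-Hubbard model and then transfer it to the continuum. Let $\nu$ be the probability measure on $\bZ$ with
\[
\nu(0)=\tfrac7{18},\qquad\nu(\pm1)=\tfrac14,\qquad\nu(\pm2)=\tfrac1{20},\qquad\nu(\pm3)=\tfrac1{180}.
\]
Its moments of order $2,4,6$ are $1,3,15$, as for the standard Gaussian. On $\bZ^3$ we set $J(y)=2\nu(y_1)\nu(y_2)\nu(y_3)$ and $(h\psi)(x)=\sum_yJ(y)(\psi(x)-\psi(x+y))$. The symbol of $h$ is
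\begin{equation}\label{eq:eps}
\eps(p)=\sum_yJ(y)(1-\cos p\cdot y)=2\big(1-e^{-p^2/2}\big)+O(|p|^8).
\end{equation}
It satisfies $\eps(p)<p^2$ for $p\ne0$, and $\eps(p)\ge cp^2$ on $[-\pi,\pi]^3$. The isotropy in (\ref{eq:eps}) will be needed only in Subsection \ref{sec:transfer}. The lattice gas is obtained from (\ref{eq:H}) by replacing $-\Delta$ with $h$ and $V$ with the on-site repulsion $U\delta_0$. Its scattering length is given by
\begin{equation}\label{eq:g}
8\pi\aa=g:=\frac U{1+U\gamma},\qquad\gamma=\int_{[-\pi,\pi]^3}\frac{dp}{(2\pi)^3}\frac1{2\eps(p)} .
\end{equation}

\begin{theorem}\label{thm:lattice}
Fix $U>0$ small enough. Let $E$ be the ground state energy of $N$ bosons on $(\bZ/L\bZ)^3$ with interaction $U\delta_0$, and let $\rho=N/L^3$. If $\rho$ is small and $L\ge\rho^{-10}$, then
\[
\big|L^{-3}E-\eW(\rho)\big|\le C\rho^3 ,
\]
with $\aa$ as in (\ref{eq:g}).
\end{theorem}

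The leading order for such models is treated in \cite{MNW}. We compare different models at fixed chemical potential $\mu>0$. Let $E_L(N,V)$ be the ground state energy on the torus of side $L$, with periodized potential, and put
\[
\cE_L(V,\mu)=L^{-3}\inf_N\big[E_L(N,V)-\mu N\big].
\]
The same quantity on the lattice is denoted by $\cE_L^\lat$.

\begin{theorem}\label{thm:compare}
Fix $U$ as in Theorem \ref{thm:lattice}. Let $V$ be as in Theorem \ref{thm:main}, with the scattering length (\ref{eq:g}). For $\mu>0$ small enough the following holds, with constants depending only on $R$.
\begin{itemize}
\item[(i)] If $V$ is bounded, then $\cE_L(V,\mu)\ge\cE_L^\lat(U\delta_0,\mu)-C\mu^3$ for all sufficiently large integers $L$. The infimum defining $\cE_L^\lat$ is attained at some $N\le C\mu L^3$.
\item[(ii)] There is a bounded, radial, compactly supported $V_0\ge0$ with scattering length $\aa$, depending only on $\aa$ and $R$, such that $\cE_L(V,\mu)\le\cE_L(V_0,\mu)+C\mu^3$ for large $L$.
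\end{itemize}
\end{theorem}

These two statements imply the main result.

\begin{proof}[Proof of Theorem \ref{thm:main}]
After a dilation, $V$ has the scattering length (\ref{eq:g}). We use the standard facts that $e$ is convex and that, for small $\mu$,
\begin{equation}\label{eq:legendre}
\lim_{L\to\infty}\cE_L(V,\mu)=\inf_{\rho'}\big[e(\rho')-\mu\rho'\big] .
\end{equation}
This is the equivalence of ensembles and of boundary conditions; see \cite{Rue} and \cite[Appendix A]{BCS}.

For the lower bound, assume first that $V$ is bounded. The function $\eW$ is convex near zero. Choose $\mu=\eW'(\rho)$, which is of order $\rho$, and let $\rho_L\le C\mu$ be the density of a lattice minimizer. If $\rho_L\ge L^{-1/10}$, Theorem \ref{thm:lattice} gives
\[
\cE_L^\lat(U\delta_0,\mu)\ge\eW(\rho_L)-\mu\rho_L-C\mu^3\ge\eW(\rho)-\mu\rho-C\rho^3 .
\]
Otherwise $\cE_L^\lat\ge-\mu L^{-1/10}$, and the same conclusion holds for large $L$, since $\eW(\rho)-\mu\rho<0$. Theorem \ref{thm:compare}(i) and (\ref{eq:legendre}) now yield $e(\rho)\ge\eW(\rho)-C\rho^3$. The constants do not depend on $\sup V$. For unbounded $V$, we apply the result to $\min(V,n)\le V$, whose scattering length tends to $\aa$ as $n\to\infty$.

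For the upper bound, let $\mu$ be the right derivative of $e$ at $\rho$. Then $0<\mu\le e(2\rho)/\rho\le C\rho$, by the leading order upper bound \cite[Theorem 2.2]{LSSY}. We combine (\ref{eq:legendre}), Theorem \ref{thm:compare}(ii) and (\ref{eq:BOSS}) for $V_0$ to get
\[
e(\rho)-\mu\rho=\lim_L\cE_L(V,\mu)\le\lim_L\cE_L(V_0,\mu)+C\mu^3\le\eW(\rho)-\mu\rho+C\rho^3 . \qedhere
\]
\end{proof}

We briefly describe the ideas behind Theorems \ref{thm:lattice} and \ref{thm:compare}. Following Lieb's simplified approach \cite{Li,CJL}, we regard the positive ground state itself, not its square, as a probability distribution. Its cumulants satisfy an exact hierarchy of equations. The difficulty is to justify a truncation of this hierarchy uniformly in the volume. On the lattice this is possible because the generating polynomial of the ground state has no zeros in a product of half-planes. Properties of this Lee-Yang type are classical for quantum spins \cite{SF}. They have been studied for ground states in \cite{WBGL}, and for the exclusion process in \cite{BBL}. Combined with the Helton-Vinnikov theorem \cite{HV,LPR}, the absence of zeros bounds all cumulants. Wu's constant then comes from two explicit integrals.

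To pass to the continuum, we deform the potential at fixed scattering length and differentiate the ground state energy. The derivative involves only the two-particle density of the exact ground state at short distances. We control this density using the fact that removing particles cannot lower the grand canonical energy. This is the mechanism behind the Schr\"odinger inequalities of M. and T. Hoffmann-Ostenhof \cite{HO}. For one special, band-limited potential, the continuum ground state can finally be used as a trial state on the lattice. Bose-Einstein condensation is not used at any point.

Section \ref{sec:lattice} contains the proof of Theorem \ref{thm:lattice}. Section \ref{sec:compare}, which can be read independently, contains the proof of Theorem \ref{thm:compare}. We write $X\asymp Y$ if $cY\le X\le CY$.

\section{The lattice gas}\label{sec:lattice}

Let $\Lambda=(\bZ/L\bZ)^3$ and $U\le1$. By Perron-Frobenius, the $N$-particle ground state $\Psi$ is unique and positive, hence invariant under translations and reflections. We encode it in the homogeneous polynomial
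\[
F(z)=\sum_{x_1,\dots,x_N\in\Lambda}\Psi(x_1,\dots,x_N)\,z_{x_1}\cdots z_{x_N}.
\]
With $\partial_x=\partial/\partial z_x$, the Hamilton operator becomes $H=\sum_x(hz)_x\partial_x+\frac U2\sum_xz_x^2\partial_x^2$. Near the point $\one=(1,\dots,1)$ we set
\[
W=\log F,\qquad\cQ_x=\partial_x^2F/F=(\partial_xW)^2+\partial_x^2W .
\]
The eigenvalue equation then reads
\begin{equation}\label{eq:master}
\sum_x(hz)_x\,\partial_xW+\frac U2\sum_xz_x^2\,\cQ_x=E .
\end{equation}

\subsection{Stability of the ground state}

A polynomial is called stable if it does not vanish when all variables have positive imaginary part. The next lemma is an instance of the theory of stability preserving operators \cite{BB}. We give the short proof.

\begin{lemma}\label{lm:stable}
The polynomial $F$ is stable.
\end{lemma}

\begin{proof}
We work with real homogeneous polynomials $P$ of degree $N$. By Hurwitz's theorem, non-zero limits of stable polynomials are stable. The kinetic energy generates the maps $P(z)\mapsto P(e^{-th}z)$. They preserve stability, because $e^{-th}$ is a stochastic matrix.

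Let $n_x=z_x\partial_x$ and $s>N$. Fix all variables except $z=z_x$ in the upper half-plane. A stable $P$ then has the form $c\prod_{j=1}^d(z-r_j)$, with $c\ne0$, $d\le N$ and $\operatorname{Im}r_j\le0$. We compute
\[
\frac{(s+n_x)P}{zP}=\frac sz+\sum_j\frac1{z-r_j},\qquad
\frac{z\,(s-n_x)P}{P}=(s-d)z+\sum_{r_j\ne0}\frac1{1/z-1/r_j}.
\]
For $\operatorname{Im}z>0$, the first expression has negative imaginary part and the second has positive imaginary part. So $1-n_x^2/s^2$ preserves stability, and so does $e^{-tn_x^2}=\lim_{s\to\infty}(1-n_x^2/s^2)^{\lfloor ts^2\rfloor}$.

The interaction equals $\frac U2\sum_xn_x^2-\frac{UN}2$. By Trotter's formula, $e^{-tH}$ preserves stability. Finally, $F$ is a multiple of $\lim_{t\to\infty}e^{-t(H-E)}(\sum_xz_x)^N$.
\end{proof}

\subsection{Bounds for the cumulants}

Let $D_\eta=\sum_x\eta_x\partial_x$. Derivatives are evaluated at $z=\one$, unless an argument is shown. Momenta belong to $\Lambda^*=(2\pi\bZ/L)^3/2\pi\bZ^3$ and are represented in $[-\pi,\pi]^3$. We abbreviate $\int dq=L^{-3}\sum_{q\in\Lambda^*}$.

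For a possibly empty tuple $\bk=(k_1,\dots,k_m)$, let $\bar k=\sum_jk_j$, and let $D_\bk$ be the product of the derivatives in the directions $(e^{ik_j\cdot x})_{x\in\Lambda}$. We define
\[
Q(\bk)=\rho^{-2}D_\bk\cQ_0,\qquad\Gamma(\bk)=N^{-1}D_\bk W\quad\text{(for $\bar k=0$ and $m\geq 1$)}.
\]
Translation invariance gives $D_\bk\cQ_x=\rho^2e^{i\bar k\cdot x}Q(\bk)$ and $D_\bk\partial_0W=\rho\,\Gamma(\bk,-\bar k)$. Our estimates are expressed through
\[
\tau(k)=\Big(\frac\rho{\rho+k^2}\Big)^{1/2},\qquad M=M(\bk)=\Big(\rho+\sum_jk_j^2\Big)^{1/2}.
\]

\begin{lemma}\label{lm:cumulants}
For every $m$ there is $C_m$, independent of $N,L,U$, such that
\[
|\Gamma(\bk)|,\ |Q(\bk)|\le C_m\prod_{j=1}^m\tau(k_j).
\]
\end{lemma}

\begin{proof}
We use the following theorem \cite{HV,LPR}. Let $p(t,u,v)$ be a real homogeneous polynomial of degree $N$ with $p(1,0,0)=1$. If $t\mapsto p(t,u,v)$ has only real zeros for all real $u,v$, then $p=\det(t+uB+vA)$ with real symmetric $N\times N$ matrices $A,B$. By Lemma \ref{lm:stable}, this applies to
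\begin{equation}\label{eq:HV}
p(t,u,v)=F(t\one+u\eta+v\eta')/F(\one),\qquad\eta,\eta'\in\bR^\Lambda .
\end{equation}

Define real numbers $\lambda_j=\lambda_j(\eta)$ by $F(t\one+\eta)=F(\one)\prod_{j=1}^N(t+\lambda_j)$. Since $F$ has positive coefficients, $|\lambda_j|\le\max_x|\eta_x|$, and $\lambda_j\ge0$ if $\eta\ge0$. Set $\|\eta\|_m=(N^{-1}\sum_j|\lambda_j|^m)^{1/m}$. This is non-decreasing in $m$. It is also a seminorm: in (\ref{eq:HV}), the numbers $\lambda_j(u\eta+v\eta')$ are the eigenvalues of $uB+vA$, so the triangle inequality for Schatten norms applies. Clearly
\begin{equation}\label{eq:DW}
D_\eta^mW=(-1)^{m-1}(m-1)!\sum_j\lambda_j^m .
\end{equation}

Next take $\eta'=\delta_x$ in (\ref{eq:HV}), with $B=\operatorname{diag}(\lambda_j)$ and $A=A^x$. Then $A^x\ge0$ and $\operatorname{tr}A^x=\partial_xW=\rho$. Moreover,
\[
\sum_x\sum_j\frac{A^x_{jj}}{t+\lambda_j}=\sum_x\partial_xW(t\one+\eta)=\sum_j\frac1{t+\lambda_j}
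\]
for large $t$. Comparing residues, we get $\sum_x\sum_jA^x_{jj}|\lambda_j|^m=N\|\eta\|_m^m$. Differentiating the determinant twice in $v$ gives
\[
\cQ_x(\one+u\eta)=\sum_{i,j}\frac{A^x_{ii}A^x_{jj}-(A^x_{ij})^2}{(1+u\lambda_i)(1+u\lambda_j)} ,
\]
where the numerators lie between $0$ and $A^x_{ii}A^x_{jj}$. Therefore, with the convention $\|\eta\|_0^0=1$,
\begin{equation}\label{eq:DQ}
\sum_x|D_\eta^m\cQ_x|\le(m+1)!\sum_x\sum_{i,j}A^x_{ii}A^x_{jj}\frac{|\lambda_i|^m+|\lambda_j|^m}2=(m+1)!\,\rho N\|\eta\|_m^m .
\end{equation}

Now let $\eta_x=\cos k\cdot x$ or $\eta_x=\sin k\cdot x$, so that $h\eta=\eps(k)\eta$. Applying $D_\eta^m$ to (\ref{eq:master}), with $m\geq 2$ even, we find
\[
m\,\eps(k)D_\eta^mW=-\frac U2\sum_x\big[D_\eta^m\cQ_x+2m\eta_xD_\eta^{m-1}\cQ_x+m(m-1)\eta_x^2D_\eta^{m-2}\cQ_x\big].
\]
By (\ref{eq:DW}), (\ref{eq:DQ}) and $\|\eta\|_m\le1$, this implies $\eps(k)\|\eta\|_m^m\le C_m\rho\|\eta\|_m^{m-2}$. Hence $\|\eta\|_m\le C_m\tau(k)$ for even $m$, and then for all $m$.

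Since $\|\cdot\|_m$ is a seminorm, polarization of (\ref{eq:DW}) and (\ref{eq:DQ}) yields
\[
|D_{\eta_1}\cdots D_{\eta_m}W|+\rho^{-1}\sum_x|D_{\eta_1}\cdots D_{\eta_m}\cQ_x|\le C_mN\prod_j\|\eta_j\|_m .
\]
We conclude by splitting each plane wave into its real and imaginary parts.
\end{proof}

\subsection{The hierarchy}

A hat on an index indicates that the corresponding momentum is omitted. Applying $D_\bk$ to (\ref{eq:master}), with $\bar k=0$, we obtain
\begin{equation}\label{eq:hier}
\sum_j\eps(k_j)\,\Gamma(\bk)=-U\rho\,T(\bk),\qquad T(\bk)=\frac12Q(\bk)+\sum_jQ(\bk_{\hat\jmath})+\sum_{i<j}Q(\bk_{\hat\imath\hat\jmath}).
\end{equation}
On the other hand, the definition of $\cQ_0$ gives, for arbitrary $\bk$,
\begin{equation}\label{eq:QP}
Q(\bk)=P(\bk)+\frac1\rho\int\Gamma(q,q',\bk)\,dq,\qquad q'=-q-\bar k .
\end{equation}
Here $P(\bk)=\rho^{-2}D_\bk(\partial_0W)^2$. By Leibniz' rule and Lemma \ref{lm:cumulants},
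\begin{equation}\label{eq:Pbd}
|P(\bk)|\le C\tau(\bar k)\prod_j\tau(k_j)\le C\rho/M^2 .
\end{equation}
The last step uses that at least two of $k_1,\dots,k_m,\bar k$ have size comparable to $\max_j|k_j|$.

We insert (\ref{eq:hier}) into (\ref{eq:QP}). Let
\[
\omega=\eps(q)+\eps(q')+\sum_j\eps(k_j)+\rho,\qquad I(\bk)=\int\frac{dq}\omega ,
\]
and write $T(q,q',\bk)=Q(\bk)+T'$. Thus $T'$ collects the terms in which at least one of $q,q'$ remains as an argument. Since $\omega\Gamma=\rho(\Gamma-UT)$, we arrive at
\begin{equation}\label{eq:loop}
\big(1+UI(\bk)\big)Q(\bk)=P(\bk)+\int\frac{\Gamma(q,q',\bk)-UT'}\omega\,dq .
\end{equation}

Note that $\omega\asymp q^2+M^2\asymp q'^2+M^2$. Consequently,
\begin{equation}\label{eq:ints}
\int\frac{\tau(q)^s}\omega\,dq\le C\begin{cases}\rho^{1/2}M^{-1/2}&s=1,\\ \rho^{3/4}M^{-1/2}&s=3/2,\\ \rho M^{-1}&s=2,\\ \rho^{3/2}M^{-2}&s=4,\end{cases}
\end{equation}
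and the same holds with $\tau(q+p)$ in place of $\tau(q)$ if $|p|\le CM$.

Because $L\ge\rho^{-10}$, the explicit Riemann sums below can be replaced by integrals with an error $O(\rho^3)$. After doing so in $I(\bk)$, we shift $q\to q-\bar k/2$. This removes the term linear in $\bar k$ and turns $\omega$ into $2\eps(q)+O(M^2)$. Hence
\begin{equation}\label{eq:Igamma}
|I(\bk)-\gamma|\le CM .
\end{equation}

\begin{lemma}\label{lm:R}
Let $U$ be small enough and define $\cR(\bk)=UQ(\bk)-gP(\bk)$. Then
\[
|Q(\bk)|\le C\rho/M^2\quad\text{for }m\le3,\qquad\qquad|\cR(\bk)|\le CU\rho/M\quad\text{for }m\le2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lm:cumulants}, $\Gamma(q,q',\bk)$ and the terms of $T'$ that retain both $q$ and $q'$ are bounded by $C\tau(q)\tau(q')$. They contribute at most $C\rho/M$ to (\ref{eq:loop}). The other terms of $T'$ are $Q(q,\bk)$, the $Q(q,\bk_{\hat\jmath})$, and the same expressions with $q'$. The latter give equal contributions.

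For $m=0$ the first claim is part of Lemma \ref{lm:cumulants}. For $1\le m\le3$, let $X_m=\max_\bk\rho^{-1}M^2|Q(\bk)|$. Then $|Q(q,\bk_{\hat\jmath})|\le X_m\tau(q)^2$, while Lemma \ref{lm:cumulants} gives $|Q(q,\bk)|\le C\tau(q)\rho^{1/2}/M$. From (\ref{eq:Pbd}), (\ref{eq:loop}), (\ref{eq:ints}) and $M\le C$, we obtain $X_m\le C+CUX_m$, with $C$ independent of $U$. For small $U$, this proves the first claim.

If $m\le2$, we now know that $|Q(q,\bk)|+|Q(q,\bk_{\hat\jmath})|\le C\tau(q)^2$. So the integral in (\ref{eq:loop}) is $O(\rho/M)$. By (\ref{eq:g}), we can rewrite (\ref{eq:loop}) as
\begin{equation}\label{eq:Req}
\cR(\bk)=g\Big[\big(\gamma-I(\bk)\big)UQ(\bk)+\int\frac{\Gamma(q,q',\bk)-UT'}\omega\,dq\Big].
\end{equation}
The second claim follows from (\ref{eq:Igamma}).
\end{proof}

From now on $U$ is fixed, and constants may depend on it. We define
\[
u(k)=-\Gamma(k,-k),\qquad g_*=UQ(\emptyset),\qquad\cS(k)=2\cR(k)+\tfrac12\cR(k,-k).
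\]
Equation (\ref{eq:master}) at $z=\one$ says that $E/L^3=g_*\rho^2/2$. Lemma \ref{lm:R} gives $g_*=g+O(\rho^{1/2})$.

For $k\ne0$, the quantity $N(1-u(k))$ is the mean of $|\sum_je^{ik\cdot x_j}|^2$ in the probability measure proportional to $\Psi$. Thus $u\le1$. The second derivatives of $W$ are homogeneous of degree $-2$, so $\Gamma(k,-k,0)=2u(k)$. It follows that
\[
P(k)=-2u(k),\qquad P(k,-k)=4u(k)+2u(k)^2 .
\]
Therefore (\ref{eq:hier}), for $\bk=(k,-k)$, takes the form
\begin{equation}\label{eq:simple}
2\eps\,u=\rho\big[g_*+g(u^2-2u)+\cS\big].
\end{equation}
If $\cS$ is dropped and $g$ is replaced by $g_*$, this is a lattice version of Lieb's simple equation \cite{Li,CJL}. The logarithmic correction is carried by $\cS$, which we compute next.

\begin{lemma}\label{lm:S}
For $|k|\ge\rho^{1/2}$, and with $\mathfrak r=\rho|k|^{-1}\big(\tau(k)^{1/2}+|k|^{1/2}\big)$, we have
\[
\cR(k)=\Big(\frac{4\pi}3-\sqrt3\Big)\frac{g^3\rho}{16\pi|k|}+O(\mathfrak r),\qquad\cR(k,-k)=O(\mathfrak r).
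\]
\end{lemma}

\begin{proof}
By Lemma \ref{lm:R}, we may assume $|k|\le1$. Notice that $M\asymp|k|$. From (\ref{eq:simple}) and Lemmas \ref{lm:cumulants} and \ref{lm:R}, we have $u=g\tau^2/2+O(\tau^4+\rho^{1/2}\tau)$ on all of $\Lambda^*$. Hence
\begin{equation}\label{eq:Qlead}
UQ(q)=-g^2\tau(q)^2+O(\tau(q)^4+\rho^{1/2}\tau(q)),\quad UQ(q,-q)=2g^2\tau(q)^2+O(\tau(q)^4+\rho^{1/2}\tau(q)).
\end{equation}
Lemma \ref{lm:R} and (\ref{eq:Pbd}) also give
\begin{equation}\label{eq:Q2}
|Q(k_1,k_2)|\le C\tau(k_1)\tau(k_2)\tau(k_1+k_2)+C\rho/M(k_1,k_2).
\end{equation}
We go through the terms under the integral in (\ref{eq:Req}).

For $\bk=(k)$, the terms $\Gamma(q,q',k)$, $Q(q,q',k)$, $Q(q,q')$, $Q(q,k)$ and $Q(q',k)$ are all bounded by $C\tau(k)\tau(q)\tau(q')+C\rho^{1/2}\tau(q)$. By (\ref{eq:ints}), they contribute $O(\mathfrak r)$. Only $Q(q)+Q(q')$ remains.

For $\bk=(k,-k)$ we have $q'=-q$, and there are three groups of negligible terms.
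\begin{itemize}
\item The terms $\Gamma(q,-q,k,-k)$, $Q(q,-q,k,-k)$ and $Q(q,-q,\pm k)$ are $O(\tau(k)\tau(q)^2)$.
\item Lemmas \ref{lm:cumulants} and \ref{lm:R} give $|Q(\pm q,k,-k)|\le C\min\{\tau(q)\tau(k)^2,\tau(q)^2\}\le C\tau(k)\tau(q)^{3/2}$.
\item By (\ref{eq:Q2}), $|Q(q,\pm k)|\le C\tau(k)\tau(q)\tau(q\pm k)+C\rho^{1/2}\tau(q)$, and similarly for $-q$.
\end{itemize}
By (\ref{eq:ints}), each group contributes $O(\mathfrak r)$. Only $Q(q,-q)$ remains.

The errors in (\ref{eq:Qlead}) also contribute $O(\mathfrak r)$, by (\ref{eq:ints}) and (\ref{eq:Igamma}). We are left with
\begin{equation}\label{eq:Rlead}
\begin{split}
\cR(k)&=g^3\Big[-\big(\gamma-I(k)\big)\tau(k)^2+2\int\frac{\tau(q)^2}\omega\,dq\Big]+O(\mathfrak r),\\
\cR(k,-k)&=2g^3\Big[\big(\gamma-I(k,-k)\big)\tau(k)^2-\int\frac{\tau(q)^2}\omega\,dq\Big]+O(\mathfrak r).
\end{split}
\end{equation}
Here we replace $\tau(q)^2$ by $\rho/q^2$, $\eps(q)$ by $q^2$, $\omega$ by $2(q+\bar k/2)^2+2b^2$, and the sums by integrals over $\bR^3$. The constant is $b=\sqrt3|k|/2$ in the first line and $b=|k|$ in the second. In $\gamma-I$ we first shift $q$, as for (\ref{eq:Igamma}). Since $\eps(q)=q^2+O(|q|^4)$, these replacements change $\gamma-I$ by $O(\rho/|k|+k^2)$, and they change $\int\tau^2/\omega$ by $O(\rho+\rho^{3/2}/k^2)$. Both errors are admissible. Now
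\[
\int_{\bR^3}\frac{dq}{(2\pi)^3}\Big[\frac1{2q^2}-\frac1{2(q^2+b^2)}\Big]=\frac b{8\pi},\qquad
\int_{\bR^3}\frac{dq}{(2\pi)^3}\frac1{2q^2((q+p)^2+b^2)}=\frac{\arctan(|p|/b)}{8\pi|p|}.
\]
In the first line of (\ref{eq:Rlead}) we have $p=k/2$, and the bracket becomes $\frac\rho{|k|}\big(\frac1{12}-\frac{\sqrt3}{16\pi}\big)$. In the second line $p=0$. There both terms in the bracket equal $\rho/(8\pi|k|)$, and they cancel.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lattice}}

By (\ref{eq:QP}), $g_*=U(1-\rho^{-1}\int u\,dk)$. The momentum $k=0$ contributes $O(1/N)$. For $k\ne0$ we insert (\ref{eq:simple}) and use $\int_{k\ne0}dk/2\eps=\gamma+O(1/L)$. Solving for $g_*$, we find
\begin{equation}\label{eq:gstar}
\frac{g_*}g=1+g\int_{k\ne0}\frac{2u-u^2}{2\eps}\,dk-\int_{k\ne0}\frac\cS{2\eps}\,dk+O(\rho).
\end{equation}

In the last integral, the region $|k|\le\rho^{1/2}$ contributes $O(\rho)$ by Lemma \ref{lm:R}. Moreover $\int_{|k|\ge\rho^{1/2}}\mathfrak r\,|k|^{-2}dk\le C\rho$. With Lemma \ref{lm:S} and $g=8\pi\aa$, we get
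\begin{equation}\label{eq:log}
\begin{split}
-\int_{k\ne0}\frac\cS{2\eps}\,dk&=-\Big(\frac{4\pi}3-\sqrt3\Big)\frac{g^3\rho}{32\pi^3}\int_{\rho^{1/2}}^1\frac{dr}r+O(\rho)\\
&=8\Big(\frac{4\pi}3-\sqrt3\Big)\rho\aa^3\log(\rho\aa^3)+O(\rho).
\end{split}
\end{equation}

To evaluate the first integral in (\ref{eq:gstar}), let $u_0\in[0,1]$ solve $2\eps u_0=\rho g(1-u_0)^2$. Put $s=2-u-u_0$, so that $0\le s\le C$. Subtracting the equation for $u_0$ from (\ref{eq:simple}) gives
\[
(2\eps+\rho gs)(u-u_0)=\rho\,(g_*-g+\cS)=O(\rho^{3/2}).
\]
Hence
\[
|(2u-u^2)-(2u_0-u_0^2)|=s|u-u_0|\le C\rho^{1/2}\min(1,\rho/\eps),
\]
and we can replace $u$ by $u_0$ in (\ref{eq:gstar}) at a cost $O(\rho)$.

The resulting integrand is a function of $\eps$. It is $O(\rho/\eps^2)$, and its derivative is $O(\rho/\eps^3)$. So replacing $\eps(k)$ by $k^2$, and the sum by an integral over $\bR^3$, costs another $O(\rho)$. With $y=1-u_0$, we then have $|k|=(\rho g)^{1/2}y/\sqrt{2(1-y)}$. Integration by parts gives
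\[
\frac g{4\pi^2}\int_0^\infty(1-y^2)\,d|k|=\frac{g^{3/2}\rho^{1/2}}{4\pi^2}\,\sqrt2\int_0^1\frac{y^2\,dy}{\sqrt{1-y}}=\frac{128}{15\sqrt\pi}\sqrt{\rho\aa^3}.
\]
Together with (\ref{eq:gstar}), (\ref{eq:log}) and $E/L^3=g_*\rho^2/2$, this proves the theorem. \qed

\section{Comparison of ground state energies}\label{sec:compare}

We treat two settings together: $X=\bR^3$ with $h=-\Delta$, and $X=\bZ^3$ with $h$ as in (\ref{eq:eps}). On the lattice, integrals are sums and $\int|\nabla\psi|^2$ denotes the Dirichlet form of $h$. We set $\Lambda=X/L\bZ^3$. A subscript $L$ on a function denotes its periodization. In statements covering both settings, $\cE_L$ also stands for $\cE_L^\lat$.

Fix a constant $A\ge1$. We call a bounded potential $V\ge0$ on $X$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item $V(x)\le A|x|^{-6}$ for $|x|\ge A$.
\item The equation $(2h+V)f=0$ has a solution $0<f\le1$ tending to $1$ at infinity, and $\sigma=Vf$ has integral $8\pi\aa$, with $1/A\le\aa\le A$.
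\item On $\bR^3$, $V$ is radial. On $\bZ^3$, $V$ is even, $V(0)\ge1/A$ and $f\ge1/2$.
\end{itemize}
Constants may depend on $A$, but not on $\sup V$. Throughout, $\mu$ is small, $\xi=\mu^{-1/2}$ and $L\ge1/\mu$.

On $\bR^3$, Newton's theorem gives
\begin{equation}\label{eq:newton}
f(x)=1-\frac1{8\pi}\int\frac{\sigma(y)\,dy}{\max(|x|,|y|)}=1-\frac\aa{|x|}+\frac1{8\pi}\int_{|y|>|x|}\Big(\frac1{|x|}-\frac1{|y|}\Big)\sigma(y)\,dy .
\end{equation}
So $f$ is radially increasing, $f\ge1/2$ for $|x|\ge2\aa$, and $f=1-\aa/|x|+O(|x|^{-4})$ at infinity. Taking $x=0$ shows that $\int\sigma(y)|y|^{-1}dy\le8\pi$. Since $\sigma$ is radial, this implies
\begin{equation}\label{eq:sigmahat}
|\hat\sigma(p)|\le C\min(1,|p|^{-1}).
\end{equation}

We view $H$ as an operator on the bosonic Fock space over $L^2(\Lambda)$. Let $\cN$ be the number operator, and let $a_x^*,a_x$ be the creation and annihilation operators. Define
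\[
K=H-\mu\cN-L^3\cE_L(V,\mu)\ge0 .
\]
Let $\Psi$ be a normalized $N$-particle vector with $K\Psi=0$; its existence is part of the next lemma. We can take $\Psi>0$. It is translation invariant and, on $\bR^3$, invariant under the symmetries of the cube and in $W^{2,p}$ for all $p<\infty$. We set
\[
\Psi_k(x_1,\dots,x_k)=a_{x_1}\cdots a_{x_k}\Psi,\qquad\ph_k=\|\Psi_k\|,\qquad\cW(x)=\int_\Lambda V_L(x-z)\,a_z^*a_z\,dz .
\]
The eigenvalue equation for $\Psi$ can be written as
\begin{equation}\label{eq:Psik}
\Big(\sum_{j}h_j+\sum_{i<j}V_L(x_i-x_j)+\sum_j\cW(x_j)+K-k\mu\Big)\Psi_k=0 ,
\end{equation}
with indices between $1$ and $k$. Since $K,\cW\ge0$ and $\ph_k\,h_j\ph_k\le\la\Psi_k,h_j\Psi_k\ra$, we obtain the Schr\"odinger inequality (compare \cite{HO})
\begin{equation}\label{eq:sub}
\Big(\sum_jh_j+\sum_{i<j}V_L(x_i-x_j)-k\mu\Big)\ph_k\le0 .
\end{equation}

\subsection{Bounds for the reduced densities}

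\begin{lemma}\label{lm:dens}
Let $V$ be admissible. The infimum defining $\cE_L(V,\mu)$ is attained, and every minimizer has $N\le C\mu L^3$. For $2\le k\le4$ and all $x_1,\dots,x_k\in X$,
\[
\ph_k(x_1,\dots,x_k)\le C\mu^{k/2}f(x_1-x_2).
\]
In particular, $V_L(x_1-x_2)\,\ph_k\le C\mu^{k/2}\sigma_L(x_1-x_2)$.
\end{lemma}

\begin{proof}
\emph{Step 1: a cell bound.} This is a crude version of the cell method of \cite{LY}. On $\bR^3$, choose $R_1\le C$ such that the ball of radius $R_1$ carries half of the mass of $\sigma$. The spherical means $\bar\psi$ of a function $\psi$ satisfy
\[
|\bar\psi(r)-\bar\psi(R_1)|^2\le\frac1{4\pi r}\int_{|x|\le R_1}|\nabla\psi|^2\qquad(r\le R_1).
\]
Integrating against $\sigma\le V$, we get $|\bar\psi(R_1)|^2\le C\int_{|x|\le R_1}(|\nabla\psi|^2+V|\psi|^2)$. On $\bZ^3$ we use $|\psi(0)|^2\le AV(0)|\psi(0)|^2$ instead.

Let $Q$ be a box with sides between $\ell$ and $2\ell$, with $\ell$ large, and let $y$ lie in the concentric box of half the size. Together with Sobolev's inequality $\inf_c\|\psi-c\|_{L^6(Q)}\le C\|\nabla\psi\|_{L^2(Q)}$, the previous bound gives
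\[
\int_Q|\psi|^2\le C\ell^3\int_Q\big(|\nabla\psi|^2+V(\cdot-y)|\psi|^2\big).
\]
Using also Poincar\'e's inequality in $y$, we see that two particles in $Q$, with Neumann boundary conditions, have energy at least $c\ell^{-3}$. We can group particles in pairs and drop all other interactions. So $n$ particles in a union of $n_0$ disjoint boxes of this kind have energy at least
\begin{equation}\label{eq:cell}
c\ell^{-3}(n-n_0).
\end{equation}
Choosing $c\ell^{-3}\approx2\mu$ gives $H-\mu\cN\ge\mu\cN-C\mu^2L^3$. Since $\cE_L\le0$, the first claim follows.

\emph{Step 2: local moments.} Let $B$ be a cube of side $\xi$ and let $n(B)$ count the particles in $B$. Choose $\chi_1^2+\chi_2^2=1$, with $\chi_1=1$ on $B$, $\chi_1=0$ outside $2B$, and $|\nabla\chi_i|\le C/\xi$. We apply the IMS formula with the functions $\prod_{i\in S}\chi_1(x_i)\prod_{i\notin S}\chi_2(x_i)$, where $S$ ranges over all sets of particles. The localization error is at most $C\mu\,n(3B)$.

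We drop the interaction between $S$ and its complement. The complement has grand canonical energy at least $L^3\cE_L$. To the particles in $S$, whose number is at least $n(B)$, we apply (\ref{eq:cell}) with $c\ell^{-3}\approx(D+1)\mu$, where $D$ is a large constant. This yields
\begin{equation}\label{eq:Klow}
K\ge D\mu\,n(B)-C\mu\,n(3B)-C_D\,\mu^2\xi^3 ,
\end{equation}
with $C$ independent of $D$.

Let $0\le\zeta\le1$ be supported in $B$, with $\zeta=1$ on $B/2$ and $|\nabla\zeta|\le C/\xi$. Put $\cM=1+\sum_i\zeta(x_i)$, and let $\la\cdot\ra$ be the expectation in $\Psi$. Since $K\Psi=0$, a double commutator computation gives
\[
\la\cM^2\Psi,K\cM^2\Psi\ra\le C\mu\la\cM^2n(3B)\ra .
\]
We have $n(B)\ge\cM-1$ and, by translation invariance, $\la n(3B)^5\ra\le C\la\cM^5\ra$. So (\ref{eq:Klow}) and H\"older's inequality imply
\[
D\la\cM^5\ra\le C\la\cM^5\ra+C_D\,\mu\xi^3\la\cM^4\ra .
\]
For $D$ large we conclude that $\la n(B)^5\ra\le C(\mu\xi^3)^5$. Hence, for $k\le4$, the mean of $\ph_k^2$ over any product of cubes of side $\xi$ is at most $C\mu^k$.

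\emph{Step 3: pointwise bounds.} By (\ref{eq:sub}), $\ph_k\le e^{k\mu t}e^{-t\sum_jh_j}\ph_k$. At $t=\xi^2$, the kernel of $e^{-th}$ on $X$ is at most $C\xi^{-3}e^{-|x|/\xi}$. Step 2 therefore gives $\ph_k\le C\mu^{k/2}$. This finishes the proof on the lattice, and on $\bR^3$ for $r=|x_1-x_2|\ge2\aa$.

For $r<2\aa$, consider $w=f(r)\,(2-r^2/4\aa^2)$. Since $f'\ge0$, we have $(-2\Delta+V)w\ge3f/\aa^2>k\mu w$. So $w$ is a positive strict supersolution for (\ref{eq:sub}) in this region. By the maximum principle, $\ph_k/w$ is largest at $r=2\aa$, where it is at most $C\mu^{k/2}$.
\end{proof}

\subsection{Structure of the ground state at short distances}

In this subsection $X=\bR^3$. We show that the dependence of $\Psi_2$ on the positions of two nearby particles is given by $f$, with a relative error $O(\mu)$ in all scalar products.

\begin{lemma}\label{lm:pair}
Let $V$ be admissible. There is a real vector $\Theta$ in Fock space, with $\|\Theta\|\le C\mu$ and $\sup_z\|a_z\Theta\|\le C\mu^{3/2}$, such that $\delta(x,y)=\Psi_2(x,y)-f(x-y)\Theta$ satisfies
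\begin{equation}\label{eq:pair}
\|\delta(x,y)\|^2+|\la\Theta,\delta(x,y)\ra|\le C\mu^3(1+|x|+|y|)^2\qquad(x,y\in\bR^3).
\end{equation}
Moreover, $\phi(r)=\la\Theta,\Psi_2(r/2,-r/2)\ra$ satisfies $|(-2\Delta+V_L)\phi|\le C\mu^3$ on $\bR^3$.
\end{lemma}

\begin{proof}
Let $\cP$ be the total momentum and let $\cU(Y)=e^{-iY\cdot\cP}$ be the translation by $Y$. Put $\psi(r)=\Psi_2(r/2,-r/2)$, so that $\Psi_2(x,y)=\cU(\frac{x+y}2)\psi(x-y)$. With $\cK=K+\cP^2/2$ and $\cW_r=\cW(r/2)+\cW(-r/2)$, equation (\ref{eq:Psik}) becomes
\begin{equation}\label{eq:rel}
\big(-2\Delta_r+V_L(r)+\cK+\cW_r-2\mu\big)\psi(r)=0 .
\end{equation}

\emph{Step 1: the energy of the remaining particles.} We claim that
\begin{equation}\label{eq:Kpsi}
\sup_r\|\cK^{1/2}\psi(r)\|\le C\mu^{3/2}.
\end{equation}
By (\ref{eq:rel}),
\[
\psi=\int_0^\infty e^{-\mu s}\,e^{-s\cK}\,e^{-s(-2\Delta+V_L)}(3\mu-\cW_r)\psi\,ds .
\]
The scalar semigroup has a non-negative kernel of mass at most one. Since $K\ge0$ commutes with $\cP$, we have $\|\cK^{1/2}e^{-s\cK}\Phi\|\le Cs^{-1/2}\|e^{-s\cP^2/4}\Phi\|$ for every vector $\Phi$. Therefore
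\begin{equation}\label{eq:duhamel}
\|\cK^{1/2}\psi(r)\|\le C\int_0^\infty e^{-\mu s}s^{-1/2}\Big(\mu^2+\sup_{r'}\|e^{-s\cP^2/4}\cW_{r'}\psi(r')\|\Big)ds .
\end{equation}

Write $e^{-s\cP^2/4}=\int G_s(Y)\,\cU(Y)\,dY$, with a Gaussian $G_s$ of integral one. Then $e^{-s\cP^2/4}\cW(r/2)\psi(r)=\int_\Lambda a_z^*\,\Xi(z)\,dz$, where
\[
\Xi(z)=\int G_s(Y)\,V_L(Y+r/2-z)\,\Psi_3(Y+r/2,Y-r/2,z)\,dY .
\]
Let $b_s(z)=(G_s*\sigma_L)(z-r/2)$. By Lemma \ref{lm:dens}, $\|\Xi(z)\|\le C\mu^{3/2}b_s(z)$ and $\|a_{z'}\Xi(z)\|\le C\mu^2b_s(z)$. The commutation relations give
\[
\begin{split}
\Big\|\int a_z^*\Xi(z)\,dz\Big\|^2&=\int\|\Xi(z)\|^2dz+\iint\la a_{z'}\Xi(z),a_z\Xi(z')\ra\,dz\,dz'\\
&\le C\mu^3\|b_s\|_{L^2(\Lambda)}^2+C\mu^4 .
\end{split}
\]
By Parseval and (\ref{eq:sigmahat}), $\|b_s\|_{L^2(\Lambda)}^2\le CL^{-3}+C\min(s^{-1/2},s^{-3/2})$. The term with $\cW(-r/2)$ is estimated in the same way. So the bracket in (\ref{eq:duhamel}) is at most $C\mu^2+C\mu^{3/2}\min(s^{-1/4},s^{-3/4})$, and (\ref{eq:Kpsi}) follows.

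Lemma \ref{lm:dens} also gives
\[
|\la\psi(r'),\cW_r\psi(r)\ra|\le2\sup\ph_3\cdot C\mu^{3/2}\int\sigma\le C\mu^3 .
\]
Combining this with (\ref{eq:rel}) and (\ref{eq:Kpsi}), we obtain
\begin{equation}\label{eq:scalar}
\big|\la\psi(r'),(-2\Delta+V_L)\psi(r)\ra\big|\le C\mu^3\qquad\text{for all }r,r' .
\end{equation}
For $|r|\le2\xi$ we may replace $V_L$ by $V$, since $V_L-V\le CL^{-6}$ there. Let $\psi^\circ$ be the spherical mean of $\psi$. We set
\[
\psi^\perp=\psi-\psi^\circ,\qquad\Theta=\psi^\circ(2\aa)/f(2\aa).
\]
The bounds on $\Theta$ and the last claim of the lemma follow from Lemma \ref{lm:dens} and (\ref{eq:scalar}).

\emph{Step 2: the radial part.} For fixed $r'$, the function $v(r)=\la\psi(r'),\psi^\circ(r)-f(r)\Theta\ra$ is radial and vanishes at $|r|=2\aa$. By (\ref{eq:scalar}), $|(-2\Delta+V)v|\le C\mu^3$ for $|r|\le2\xi$.

For $|r|\le2\aa$, the maximum principle gives $|v|\le C\mu^3$. For larger $|r|$ we have $f\ge1/2$, and we integrate the radial inequality $|(r^2f^2(v/f)')'|\le C\mu^3r^2$ twice. Thus $|v(r)|\le C\mu^3(1+|r|)^2$. Averaging over $r'$ in spheres, we find
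\begin{equation}\label{eq:rad}
\|\psi^\circ(r)-f(r)\Theta\|^2+|\la\Theta,\psi^\circ(r)-f(r)\Theta\ra|\le C\mu^3(1+|r|)^2\qquad(|r|\le2\xi).
\end{equation}

\emph{Step 3: the non-radial part.} Let $Y=\|\psi^\perp\|^2$ and $\phi^\perp=\la\Theta,\psi^\perp\ra$. Since $V\ge0$ is radial, (\ref{eq:scalar}) implies, for $|r|\le2\xi$,
\begin{equation}\label{eq:YZ}
\Delta Y\ge2\|\nabla\psi^\perp\|^2-C\mu^3,\qquad\Delta(\phi^\perp)^2\ge2|\nabla\phi^\perp|^2-C\mu^3|\phi^\perp|,\qquad\Delta|\phi^\perp|\ge-C\mu^3 .
\end{equation}
The function $\psi$ is even, so $\psi^\perp$ contains only spherical harmonics of degree at least $2$. The function $\phi$ has the symmetries of the cube, so $\phi^\perp$ contains only harmonics of degree at least $4$. The spherical means $\bar Y$ of $Y$ and $\bar Z$ of $(\phi^\perp)^2$ therefore obey
\[
\Delta\bar Y\ge\frac{12}{r^2}\bar Y-C\mu^3,\qquad\Delta\bar Z\ge\frac{40}{r^2}\bar Z-C\mu^3\bar Z^{1/2}\ge\frac{30}{r^2}\bar Z-C\mu^6r^2 .
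\]
Both vanish at the origin. At $|r|=2\xi$ we have $\bar Y\le C\mu^2$ and $\bar Z\le C\mu^4$. Since $\Delta r^2=6$ and $\Delta r^4=20r^2$, the maximum principle yields $\bar Y\le C\mu^3r^2$ and $\bar Z\le C\mu^6r^4$.

We now use the first and third inequalities in (\ref{eq:YZ}) and the mean value inequality on the ball of radius $|r|$ around $r$. This gives the pointwise bound
\begin{equation}\label{eq:perp}
Y(r)+|\phi^\perp(r)|\le C\mu^3r^2\qquad(|r|\le\xi).
\end{equation}

\emph{Step 4: conclusion.} Let $\delta_0(r)=\psi(r)-f(r)\Theta$. By (\ref{eq:rad}) and (\ref{eq:perp}), $\|\delta_0\|^2+|\la\Theta,\delta_0\ra|\le C\mu^3(1+|r|)^2$ for $|r|\le\xi$. For $|r|>\xi$ the same bound holds, because the left side is at most $C\mu^2$.

With $\cU=\cU(\frac{x+y}2)$, we have $\delta(x,y)=f\,(\cU-1)\Theta+\cU\delta_0$. By (\ref{eq:Kpsi}), $\|(\cU-1)\Theta\|\le C\mu^{3/2}|x+y|$. Finally,
\[
\la\Theta,(\cU-1)\Theta\ra=-\tfrac12\|(\cU-1)\Theta\|^2,\qquad\la\Theta,\cU\delta_0\ra=\la\Theta,\delta_0\ra+\la(\cU^*-1)\Theta,\delta_0\ra .
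\]
This proves (\ref{eq:pair}).
\end{proof}

\subsection{Changing the potential}

\begin{lemma}\label{lm:change}
Let $V_0,V_1$ be admissible potentials on $X$ with the same scattering length, and with scattering solutions $f_0,f_1$. Assume that $|f_1-f_0|\le C(1+|x|)^{-4}$; on $\bR^3$ this is automatic by (\ref{eq:newton}).
\begin{itemize}
\item[(a)] If $f_1\le f_0$, then $\cE_L(V_1,\mu)\le\cE_L(V_0,\mu)+C\mu^3$.
\item[(b)] If $X=\bR^3$ and $L$ is large enough, depending on $\mu,V_0,V_1$, then
\[
\cE_L(V_1,\mu)\ge\cE_L(V_0,\mu)-C\mu^3\Big(1+\int V_0(x)(1+|x|)^2dx\Big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $t\in[0,1]$ we interpolate the scattering solutions linearly, setting
\[
f_t=(1-t)f_0+tf_1,\qquad V_t=\frac{(1-t)f_0V_0+tf_1V_1}{f_t}.
\]
Then $V_t$ is admissible, with scattering solution $f_t$. Its derivative $\dot V_t=(V_1-V_0)f_0f_1/f_t^2$ has a sign that is independent of $t$. So its negative part satisfies
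\begin{equation}\label{eq:neg}
\int_0^1(\dot V_t)_-\,dt=(V_0-V_1)_+\le V_0 .
\end{equation}
We now drop the index $t$ and write $\dot f=f_1-f_0$. Differentiating the scattering equation gives
\begin{equation}\label{eq:dotV}
\dot Vf=-(2h+V)\dot f .
\end{equation}

By Lemma \ref{lm:dens}, $\cE_L(V_t,\mu)$ is the minimum of finitely many smooth functions of $t$. It is therefore Lipschitz. By the Hellmann-Feynman formula, for almost every $t$,
\begin{equation}\label{eq:HF}
\frac d{dt}\cE_L(V_t,\mu)=\frac12\int_X\dot V(r)\,\ph(r)^2\,dr .
\end{equation}
Here $\ph(x-y)=\ph_2(x,y)$ refers to a ground state for $V_t$. The integrations by parts below are justified by the decay of $\dot f$.

(a) Let $\theta=\ph/f$, so that $\theta\le C\mu$ by Lemma \ref{lm:dens}. The operator $-f^{-1}(2h+V)f$ is a Markov generator. By convexity of the square and (\ref{eq:sub}),
\[
(2h+V)(f\theta^2)\le2\theta\,(2h+V)(f\theta)\le4\mu f\theta^2 .
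\]
Using (\ref{eq:dotV}) and $\dot f\le0$, we find
\[
\int\dot V\ph^2=\int(-\dot f)\,(2h+V)(f\theta^2)\le4\mu\int|\dot f|\,f\theta^2\le C\mu^3 .
\]
The claim follows by integrating (\ref{eq:HF}).

(b) We use the notation of Lemma \ref{lm:pair}, with $\delta=\delta(r/2,-r/2)$. Then $\ph^2=\|\delta\|^2+2f\phi-f^2\|\Theta\|^2$. By (\ref{eq:dotV}), $\int\dot Vf^2=0$, and therefore
\[
\int\dot V\ph^2=\int\dot V\|\delta\|^2-2\int\dot f\,(-2\Delta+V_L)\phi+2\int\dot f\,(V_L-V)\phi .
\]
By Lemma \ref{lm:pair}, the first term is at least $-C\mu^3\int\dot V_-(1+|r|)^2$, and the second is $O(\mu^3)$. The third tends to zero as $L\to\infty$, uniformly in $t$, by dominated convergence. We integrate (\ref{eq:HF}) and use (\ref{eq:neg}).
\end{proof}

Part (b) involves only the negative part of $\dot V$. This is why its constant stays bounded when $V_1$ approaches a hard core.

\subsection{From the continuum to the lattice}\label{sec:transfer}

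From now on $h$ is the lattice operator, and $g=8\pi\aa$ is given by (\ref{eq:g}), with $U\gamma\le1$. Let $G>0$ be the kernel of $h^{-1}$ on $\bZ^3$, so that $G\le G(0)=2\gamma$. The potential $U\delta_0$ is admissible, with scattering solution $f_U=1-gG/2$.

Fix a radial $\zeta\in C_c^\infty(\bR^3)$ with $0\le\zeta\le1$, $\zeta=1$ for $|p|\le1$, and $\zeta=0$ for $|p|\ge2$. By (\ref{eq:eps}), the functions
\begin{equation}\label{eq:symbols}
\eps(p)/p^2\qquad\text{and}\qquad(p^2-\eps(p))/|p|^4
\end{equation}
are positive for $|p|\le2$. The first has bounded derivatives up to order six. The second is a smooth function plus a term whose derivatives of order $j$ are $O(|p|^{4-j})$. So their quotient and their square roots have six integrable derivatives on $\{|p|\le2\}$. After multiplication by $\zeta$, the inverse Fourier transforms of these functions are $O((1+|x|)^{-6})$. Since $1/\eps-1/p^2$ is the quotient of the second function by the first, we obtain in particular
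\begin{equation}\label{eq:green}
G(n)=\frac1{4\pi|n|}+O(|n|^{-6}).
\end{equation}

\begin{lemma}\label{lm:special}
There are admissible potentials $V_*$ on $\bR^3$ and $V_\#$ on $\bZ^3$, both with scattering length $\aa$, such that the following holds. The scattering solution $f_*$ of $V_*$ has Fourier transform supported in $\{|p|\le1\}$. Its restriction to $\bZ^3$ is the scattering solution of $V_\#$. Finally, $0\le f_*(n)-f_U(n)\le C(1+|n|)^{-4}$ for all $n\in\bZ^3$.
\end{lemma}

\begin{proof}
Convolve $(1+x^2)^{-3}$ with a non-negative radial Schwartz function whose Fourier transform is supported in the unit ball. After normalization, this gives a radial $\sigma_1\asymp(1+|x|)^{-6}$ with integral one. For a large constant $\lambda$, define
\[
\sigma_*(x)=g\lambda^{-3}\sigma_1(x/\lambda),\qquad f_*=1-\tfrac12(-\Delta)^{-1}\sigma_*,\qquad\sigma_\#=2\eps(-i\nabla)(1-f_*).
\]
Then $0\le1-f_*\le C/\lambda$ and $\hat\sigma_\#=\eps(p)p^{-2}\hat\sigma_*$.

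The multiplier $\zeta(q)\big(\lambda^2q^{-2}\eps(q/\lambda)-1\big)$ and its derivatives up to order six are $O(\lambda^{-2})$. So its kernel is $O(\lambda^{-2}(1+|x|)^{-6})$. After rescaling, this shows that $|\sigma_\#-\sigma_*|\le C\lambda^{-2}\sigma_*$. Hence $\sigma_\#\asymp\sigma_*$ for large $\lambda$.

We set $V_*=\sigma_*/f_*$ on $\bR^3$ and $V_\#=\sigma_\#/f_*$ on $\bZ^3$. Both scattering equations hold by construction, and $\sum_n\sigma_\#(n)=\hat\sigma_\#(0)=g$ by Poisson summation.

For $n\ne0$, (\ref{eq:newton}) and (\ref{eq:green}) give
\[
f_*(n)-f_U(n)=\frac1{8\pi}\int_{|y|>|n|}\Big(\frac1{|n|}-\frac1{|y|}\Big)\sigma_*(y)\,dy+O(|n|^{-6}).
\]
The first term lies between $c|n|^{-4}$ and $C_\lambda|n|^{-4}$, with $c>0$ independent of $\lambda\ge1$. So $f_*\ge f_U$ outside a ball whose radius does not depend on $\lambda$. Inside this ball, $f_*-f_U\ge gG/2-C/\lambda>0$ if $\lambda$ is large.
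\end{proof}

\begin{lemma}\label{lm:transfer}
For small $\mu$ and integer $L\ge1/\mu$, we have $\cE_L^\lat(V_\#,\mu)\le\cE_L(V_*,\mu)+C\mu^3$.
\end{lemma}

\begin{proof}
We embed the lattice into the continuum with a scaling function of Meyer type. Choose a real even $\hat\chi\in C_c^\infty(\bR^3)$ with $\hat\chi=1$ for $|p|\le1$ and $\sum_{m\in\bZ^3}\hat\chi(p+2\pi m)^2=1$. The periodizations of the functions $\chi(\cdot-n)$, for $n\in(\bZ/L\bZ)^3$, are orthonormal. So the operators $c_n=\int_{\bR^3}\chi(x-n)a_x\,dx$ and their adjoints satisfy the lattice commutation relations.

Let $\Pi$ be the projection onto the span of these functions. It commutes with $\eps(-i\nabla)$, and its range contains all plane waves with $|p|\le1$. In particular, $1-\Pi\le-\Delta$. Written in terms of the $c_n$, the lattice kinetic energy is $d\Gamma(\Pi\eps)\le d\Gamma(\eps)$, and the lattice number operator is $d\Gamma(\Pi)\ge\cN-d\Gamma(-\Delta)$.

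Let $\Psi$ be the continuum ground state for $V_*$. Since $\cE_L\le0$, Lemma \ref{lm:dens} gives $\la d\Gamma(-\Delta)\ra\le\mu N\le C\mu^2L^3$. Evaluating the lattice Hamiltonian in $\Psi$, we find
\begin{equation}\label{eq:trial}
\begin{split}
\cE_L^\lat(V_\#,\mu)-\cE_L(V_*,\mu)\le\;&-L^{-3}\la d\Gamma(p^2-\eps(p))\ra\\
&+\frac12\sum_{n\in\bZ^3}V_\#(n)\|c_0c_n\Psi\|^2-\frac12\int V_*(r)\ph_2(r,0)^2dr+C\mu^3 .
\end{split}
\end{equation}

We apply Lemma \ref{lm:pair}. Since $\hat\chi=1$ on the spectrum of $f_*$, we have $c_0c_n\Psi=f_*(n)\Theta+\delta'$, with $\|\delta'\|^2+|\la\Theta,\delta'\ra|\le C\mu^3(1+|n|)^2$. Both potentials have finite second moments. So the second line of (\ref{eq:trial}) equals
\begin{equation}\label{eq:pot}
\frac{\|\Theta\|^2}2\Big(\sum_nV_\#f_*^2-\int V_*f_*^2\Big)+O(\mu^3).
\end{equation}

For the kinetic term, let $b(p)=\zeta(p)\sqrt{p^2-\eps(p)}$, with kernel $\check b$, and let $\beta=\check b*f_*$. Then $\hat\beta=-b\,\hat\sigma_*/2p^2$. By the discussion after (\ref{eq:symbols}), both $\check b$ and $\beta$ are $O((1+|x|)^{-6})$. Define
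\[
\Phi_1=\int\check b(x)\,a_x\Psi\,dx,\qquad\Phi_2=\int\beta(y)\,a_y^*\Theta\,dy .
\]
By translation invariance and Cauchy-Schwarz,
\[
L^{-3}\la d\Gamma(p^2-\eps(p))\ra\ge\|\Phi_1\|^2\ge2\la\Phi_2,\Phi_1\ra-\|\Phi_2\|^2 .
\]
Lemma \ref{lm:pair} gives
\[
\begin{split}
\la\Phi_2,\Phi_1\ra&=\iint\check b(x)\beta(y)\la\Theta,\Psi_2(x,y)\ra\,dx\,dy=\|\Theta\|^2\|\beta\|_2^2+O(\mu^3),\\
\|\Phi_2\|^2&=\|\beta_L\|_{L^2(\Lambda)}^2\|\Theta\|^2+\Big\|\int\beta(y)a_y\Theta\,dy\Big\|^2=\|\Theta\|^2\|\beta\|_2^2+O(\mu^3).
\end{split}
\]
So the first term on the right of (\ref{eq:trial}) is at most $-\|\Theta\|^2\|\beta\|_2^2+C\mu^3$.

It remains to compute $\|\beta\|_2^2$. We use that $\zeta=1$ on the spectrum of $f_*$ and that $\int\sigma_*=\int\sigma_\#$. We also apply Poisson summation to $\sigma_\#f_*$, whose spectrum lies in $\{|p|\le2\}$. The result is
\[
\|\beta\|_2^2=\frac12\int(\sigma_*-\sigma_\#)(1-f_*)=\frac12\int(\sigma_\#-\sigma_*)f_*=\frac12\Big(\sum_nV_\#f_*^2-\int V_*f_*^2\Big).
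\]
Thus the kinetic term cancels the main term in (\ref{eq:pot}).
\end{proof}

\subsection{Proof of Theorem \ref{thm:compare}}

All potentials below are admissible, with a constant $A$ depending only on $R$.

(i) We apply, in this order, Lemma \ref{lm:change}(b) with $(V_0,V_1)=(V_*,V)$, Lemma \ref{lm:transfer}, and Lemma \ref{lm:change}(a) with $(V_0,V_1)=(V_\#,U\delta_0)$. The hypotheses of the last step hold by Lemma \ref{lm:special}. For large $L$, we obtain
\[
\cE_L(V,\mu)\ge\cE_L(V_*,\mu)-C\mu^3\ge\cE_L^\lat(V_\#,\mu)-C\mu^3\ge\cE_L^\lat(U\delta_0,\mu)-C\mu^3 .
\]
The bound on the number of particles is contained in Lemma \ref{lm:dens}.

(ii) Let $\sigma_0$ be the multiple of the indicator function of $\{2R<|x|<3R\}$ that has integral $8\pi\aa$. Define $f_0=1-\frac12(-\Delta)^{-1}\sigma_0$ and $V_0=\sigma_0/f_0$. By (\ref{eq:newton}), $f_0\ge1-\aa/\max(|x|,2R)\ge1/2$. So $V_0$ is bounded, and it has scattering length $\aa$.

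If $V$ is bounded, its scattering solution satisfies $f\le1-\aa/\max(|x|,R)\le f_0$. The claim then follows from Lemma \ref{lm:change}(a), for all $L\ge1/\mu$.

For general $V$, we apply this to $V^{(n)}=\min(V,n)$, whose scattering length increases to $\aa$. The potential $V_0$ constructed above is increasing in $\aa$. Hence $\cE_L(V^{(n)},\mu)\le\cE_L(V_0,\mu)+C\mu^3$, uniformly in large $n$. At fixed $L$, the minimizing particle numbers stay bounded, by Lemma \ref{lm:dens}. Monotone convergence of quadratic forms then gives $\cE_L(V^{(n)},\mu)\to\cE_L(V,\mu)$. This concludes the proof. \qed

\end{document}
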